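\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage[top=25mm, bottom=25mm, left=28mm, right=28mm]{geometry}
\usepackage[bookmarks=false,hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}

\title{Polynomial bounds for monochromatic odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $L(k)$ be the largest possible length of a shortest monochromatic odd cycle in a $k$-edge-colouring of $K_{2^k+1}$. The problem of estimating $L(k)$ goes back to Erd\H os and Graham. The best known bounds were $2^{\Omega(\sqrt{\log k})}\leq L(k)\leq O(k^{3/2}2^{k/2})$, due to Day and Johnson and to Janzer and Yip, respectively. We show that $L(k)$ grows polynomially: $\Omega(k^{0.436})\leq L(k)\leq O(k^2)$. The upper bound is a rank argument using anticommuting matrices, and the lower bound is an explicit construction.
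\end{abstract}

\section{Introduction}

A central theme of Ramsey theory is to determine which monochromatic subgraphs must appear when the edges of a complete graph are coloured with $k$ colours. For odd cycles and large $k$, the picture has changed considerably in the recent past. Axenovich, Cames van Batenburg, Janzer, Michel and Rundstr\"om \cite{ACJMR} proved that the $k$-colour Ramsey number of $C_{2\ell+1}$ is at most $(4\ell)^kk^{k/\ell}$. Steiner \cite{Steiner}, adapting a construction of OpenAI for triangles, showed that it is superexponential in $k$ for each fixed $\ell$.

If any odd length is acceptable, then the threshold is known exactly, since $K_n$ is a union of $k$ bipartite graphs if and only if $n\leq 2^k$. The pigeonhole argument behind this fact says nothing about the length of the cycle that it finds, which led Erd\H os and Graham to the following question.

\begin{problem}[Erd\H os and Graham \cite{EG}]
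Estimate $L(k)$, the maximum over all $k$-edge-colourings of $K_{2^k+1}$ of the length of a shortest monochromatic odd cycle.
\end{problem}

Day and Johnson showed that $L(k)$ tends to infinity, and theirs has remained the best lower bound.

\begin{theorem}[Day and Johnson \cite{DJ}]
$L(k)\geq 2^{\Omega(\sqrt{\log k})}$.
\end{theorem}

In the other direction, Gir\~ao and Hunter \cite{GH} proved that $L(k)\leq 2^k/k^{1-o(1)}$. Janzer and Yip then used the Lov\'asz theta function to halve the exponent.

\begin{theorem}[Janzer and Yip \cite{JY}]
$L(k)=O(k^{3/2}2^{k/2})$.
\end{theorem}

Shorter cycles were known to exist when there are vertices to spare. On $(1+\delta)2^k$ vertices, where $0<\delta\leq 1$, there is a monochromatic odd cycle of length at most $4k^{3/2}\delta^{-1/2}$ by \cite{JY}, and one of length $O(\delta^{-1}k\log k)$ by \cite{ACJMR}. In the problem of Erd\H os and Graham, however, $\delta=2^{-k}$. Luo and Xu \cite{LX} recently extended both theorems above to subgraphs of higher chromatic number.

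We prove that $L(k)=k^{\Theta(1)}$. Our first result replaces the exponential upper bound by a quadratic one.

\begin{theorem}\label{thm:upper}
For every positive integer $k$, we have $L(k)\leq 2400k^2$.
\end{theorem}

Our second result shows that a polynomial is necessary. Throughout the paper, $\beta=0.4361\ldots$ is the real number satisfying $5^\beta+2\cdot(5/2)^\beta=5$.

\begin{theorem}\label{thm:lower}
We have $L(k)=\Omega\big((k/\log k)^{\beta}\big)$. In particular, $L(k)=\Omega(k^{0.436})$.
\end{theorem}

Both arguments also apply to a related question on Shannon capacity. For odd $g\geq 3$, let $\kappa(g)$ be the least $k$ for which the $k$th strong power of $\overline{C_g}$ has an independent set of size $2^k+1$. Bohman and Holzman \cite{BH} proved that $\kappa(g)\leq 2^{(g-3)/2}$, and Zhu \cite{Zhu} improved this to $\kappa(g)\leq\exp(O(\log^2 g))$.

\begin{theorem}\label{thm:cycles}
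For odd $g\geq 3$, we have $g/20<\kappa(g)\leq O(g^{1/\beta}\log g)$.
\end{theorem}

Since $1/\beta<2.3$, it follows that the Shannon capacity of $\overline{C_g}$ is at least $2+2^{-O(g^{2.3})}$.

\subsection{Proof overview}

The upper bound is modelled on an algebraic proof that $k$ bipartite graphs can cover $K_n$ only if $n\leq 2^k$. Describe the $i$th bipartition by signs $U_{i,v}\in\{-1,1\}$. The matrix with entries $1+U_{i,v}U_{i,w}$ has rank at most $2$ and vanishes on the edges of colour $i$. The entrywise product of these $k$ matrices is $2^kI$ and has rank at most $2^k$, so $n\leq 2^k$. As in the bound of Haemers \cite{Haemers} and its fractional version (see \cite{BC}), we may use block matrices here, and replace the signs by unitary matrices. Our proof has two steps.
\begin{enumerate}
\item The argument tolerates errors. If $U_{i,w}$ is close to $-U_{i,v}$ on the edges of colour $i$, in a suitable norm, and the $k$ errors add up to a small constant, then the product is still invertible. We therefore obtain $n\leq 2^k$ with no loss at all.
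\item An $n$-vertex graph without odd cycles of length at most $g$ admits such unitary matrices with error about $(\log n)/g$. Each ball of radius less than $g/2$ is bipartite, and we add up the signs given by different balls using anticommuting matrices as coefficients, so that they cannot cancel.
\end{enumerate}
The total error is about $k(\log n)/g$, which is small once $g$ is a large multiple of $k^2$.

For the lower bound, we start from the construction of Day and Johnson, in the form given by Zhu \cite{Zhu}. Apart from one special vertex, each vertex has a position in each colour, and edges join vertices with neighbouring positions. To add a colour, one replaces every vertex by two copies indexed by $z\in\{0,1\}$, and replaces one of its positions $p$ by the pair $(p+2z,\,2p-z)$. This lengthens the odd cycles in the old colour only by $2$. We let $z$ range over a long interval instead, so that the cycles grow by a constant factor on both sides. The main work is to find a condition that survives repeated steps of this kind, and that allows each many-valued coordinate to be simulated by polynomially many colours at the end.

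\section{Proofs}

\subsection{The upper bound}

We use the Lov\'asz theta function \cite{Lovasz} only through a crude estimate. For a graph $G$ on $[n]$, recall that $\vartheta(\overline G)$ is the least $t$ for which there are real unit vectors $c,x_1,\dots,x_n$ with $x_v\cdot x_w=0$ for all $vw\in E(G)$ and $(c\cdot x_v)^{-2}\leq t$ for all $v$. It satisfies $\vartheta(\overline G)\leq\chi(G)$.

\begin{lemma}[Janzer and Yip {\cite[Lemma 2.8]{JY}}]\label{lem:theta}
If $g$ is odd and every odd cycle in the $n$-vertex graph $G$ is longer than $g$, then $\vartheta(\overline G)\leq 2+\frac12\big((2n-2)^{1/g}-1\big)^2$.
\end{lemma}

A \emph{kernel of order $D$} is an array $K=(K(v,w))_{v,w\in[n]}$ of complex $D\times D$ matrices, which we also regard as an $nD\times nD$ matrix. It is \emph{scalar} if $D=1$. For kernels $K,K'$ of any orders, define
$$(K\circ K')(v,w)=K(v,w)\otimes K'(v,w).$$
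This is a principal submatrix of $K\otimes K'$. Hence its rank is at most the product of the two ranks, and it is positive semidefinite if $K$ and $K'$ are. We write $\preceq$ for the positive semidefinite order and $\|\cdot\|$ for the operator norm.

We measure errors by a weighted version of the Schur multiplier norm.

\begin{df}
Let $G$ be a graph on $[n]$ and let $\eta:[n]\to[0,\infty)$. A kernel $K$ is \emph{$\eta$-small on $G$} if there are matrices $Y_v,Z_v$ $(v\in[n])$, all of the same shape, such that $\|Y_v\|^2,\|Z_v\|^2\leq\eta(v)$ for all $v$, and $K(v,w)=Y_v^*Z_w$ for every ordered pair $(v,w)$ of adjacent vertices.
\end{df}

\begin{lemma}\label{lem:rules}
Let $K$ be $\eta$-small and let $K'$ be $\eta'$-small on $G$. Then $zK$ is $|z|\eta$-small for every $z\in\mathbb C$, the kernel $K\circ K'$ is $\eta\eta'$-small, and, if the orders agree, $K+K'$ is $(\eta+\eta')$-small. Moreover, a limit of $\eta$-small kernels of order $D$ is $\eta$-small.
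\end{lemma}

\begin{proof}
For $zK$, rescale the matrices. For $K\circ K'$, use $Y_v\otimes Y'_v$ and $Z_v\otimes Z'_v$. For $K+K'$, stack $Y_v$ on top of $Y'_v$ and $Z_v$ on top of $Z'_v$. Finally, the definition depends only on the inner products between the $2nD$ columns of the matrices $Y_v,Z_v$. We may therefore assume that these matrices have $2nD$ rows, and the last claim follows by compactness.
\end{proof}

The next lemma is the first step from the overview.

\begin{lemma}\label{lem:rank}
Let $G_1,\dots,G_k$ be graphs on $[n]$ whose union is $K_n$, with $\vartheta(\overline{G_i})\leq 3$ for all $i$. Suppose that for each $i$ there are unitary $D_i\times D_i$ matrices $U_{i,v}$ $(v\in[n])$ such that the kernel
$$B_i(v,w)=I+U_{i,v}^*U_{i,w}$$
is $\eta_i$-small on $G_i$. If $\sum_{i=1}^k\eta_i(v)\leq 1/5$ for every $v\in[n]$, then $n\leq 2^k$.
\end{lemma}

\begin{proof}
We first treat a single graph $G=G_i$, and drop the index $i$. The kernel $B$ is positive semidefinite and has rank at most $2D$, and $B(v,v)=2I$.

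Take vectors $c,x_1,\dots,x_n$ showing that $\vartheta(\overline G)\leq 3$, and put $y_v=x_v/(c\cdot x_v)-c$. The scalar kernel
$$S(v,w)=y_v\cdot y_w=\frac{x_v\cdot x_w}{(c\cdot x_v)(c\cdot x_w)}-1$$
is positive semidefinite, equals $-1$ on the edges of $G$, and has $S(v,v)\leq 2$. Take matrices $Y_v,Z_v$ showing that $B$ is $\eta$-small, and define
$$A(v,w)=\tfrac14(Y_v-Z_v)^*(Y_w-Z_w)+\tfrac14S(v,w)\,(Y_v+Z_v)^*(Y_w+Z_w).$$
Then $A\succeq 0$ and $\|A(v,v)\|\leq 3\eta(v)$. If $vw$ is an edge, then
$$A(v,w)=-\tfrac12(Y_v^*Z_w+Z_v^*Y_w)=-\tfrac12\big(B(v,w)+B(w,v)^*\big)=-B(v,w).$$
Thus the kernels $P=B+A$ and $Q=A+S\circ A$ both vanish on the edges of $G$. They satisfy $0\preceq B\preceq P$ and $0\preceq A\preceq Q$. Since $P(v,v)\succeq 2I$, we also have
\begin{equation}\label{eq:diagonal}
Q(v,v)\preceq 9\eta(v)I\preceq\tfrac92\eta(v)P(v,v).
\end{equation}

Now restore the indices, and let $\mathbf B=B_1\circ\dots\circ B_k$ and $\mathbf P=P_1\circ\dots\circ P_k$. Telescoping gives
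\begin{align*}
\mathbf P-\mathbf B&=\sum_{i=1}^k B_1\circ\dots\circ B_{i-1}\circ A_i\circ P_{i+1}\circ\dots\circ P_k\\
&\preceq\sum_{i=1}^k P_1\circ\dots\circ P_{i-1}\circ Q_i\circ P_{i+1}\circ\dots\circ P_k.
\end{align*}
Any two distinct vertices are adjacent in some $G_j$, so $\mathbf P$ and all terms of the last sum are block diagonal. By (\ref{eq:diagonal}), the block of this sum at $v$ is at most $\frac92\sum_i\eta_i(v)\mathbf P(v,v)\preceq\frac9{10}\mathbf P(v,v)$. It follows that $\mathbf B\succeq\frac1{10}\mathbf P\succeq\frac{2^k}{10}I$. Hence $\mathbf B$ is invertible, and
$$n\prod_{i=1}^kD_i=\operatorname{rank}\mathbf B\leq\prod_{i=1}^k\operatorname{rank}B_i\leq 2^k\prod_{i=1}^kD_i.$$
This gives $n\leq 2^k$.
\end{proof}

For the second step, we need to know that the increments of a slowly varying function form a small kernel. The proof uses a power series device familiar from Krivine's work on Grothendieck's inequality \cite{Krivine}.

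\begin{lemma}\label{lem:lipschitz}
Let $\lambda>0$, and let $u:[n]\to(0,\infty)$ satisfy $|\ln u(v)-\ln u(w)|\leq 2\lambda$ for all edges $vw$ of a graph $G$. Then the scalar kernel $u(v)-u(w)$ is $(2\sinh\lambda)u$-small on $G$.
\end{lemma}

\begin{proof}
Let $\theta_v=\frac{\pi}{4\lambda}\ln u(v)$ and $K(v,w)=\sin(\theta_v-\theta_w)$. This is the inner product of the unit vectors $(\sin\theta_v,-\cos\theta_v)$ and $(\cos\theta_w,\sin\theta_w)$, so $K$ is $1$-small. If $vw$ is an edge, then $|\theta_v-\theta_w|\leq\pi/2$, and therefore
$$u(v)-u(w)=\sqrt{u(v)u(w)}\,F(K(v,w)),\qquad\text{where }F(y)=2\sinh\Big(\frac{2\lambda}{\pi}\arcsin y\Big).$$
The Taylor coefficients of $\sinh$ and $\arcsin$ are nonnegative. So on $[-1,1]$, the function $F$ is given by a power series with nonnegative coefficients whose sum is $F(1)=2\sinh\lambda$. By Lemma~\ref{lem:rules}, the kernel $F(K(v,w))$ is $(2\sinh\lambda)$-small. The kernel $\sqrt{u(v)u(w)}$ is $u$-small, and the result follows by taking the product.
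\end{proof}

We can now construct the unitary matrices. They depend on weights $\omega_c$, which will be chosen at random later.

\begin{lemma}\label{lem:unitary}
Let $\rho$ be a positive integer and let $G$ be a graph on $[n]$ with no odd cycle of length at most $2\rho$. Let $\lambda,\omega_1,\dots,\omega_n>0$ and $W=\max_{c,c'}\omega_c/\omega_{c'}$. For $c,v\in[n]$, put
$$d_c(v)=\min\{\dist_G(c,v),\rho\},\qquad a_c(v)=\omega_ce^{-\lambda d_c(v)},\qquad R(v)=\frac{\sum_c a_c(v)}{\max_c a_c(v)}.$$
Then there are unitary matrices $U_v$ such that the kernel $I+U_v^*U_w$ is $\eta$-small on $G$, where
$$\eta(v)=(2\sinh\lambda)R(v)+2nWe^{-\lambda\rho}.$$
\end{lemma}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_n$ be Hermitian matrices with $\Gamma_c^2=I$ and $\Gamma_c\Gamma_{c'}=-\Gamma_{c'}\Gamma_c$ for $c\neq c'$. For example, one can take
$$\Gamma_c=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(c-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(n-c)}.$$
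Following Tsirelson \cite{Tsirelson}, we use these to turn unit vectors into unitary matrices. Set
$$r(v)=\Big(\sum_ca_c(v)^2\Big)^{1/2},\qquad u_c(v)=\frac{a_c(v)}{r(v)},\qquad\sigma_c(v)=(-1)^{d_c(v)},$$
and let $U_v=\sum_c\sigma_c(v)u_c(v)\Gamma_c$. Then $U_v$ is Hermitian and $U_v^2=\sum_cu_c(v)^2I=I$. So $U_v$ is unitary, and
\begin{equation}\label{eq:expand}
I+U_v^*U_w=U_v^*(U_v+U_w)=\sum_c\big(\sigma_c(v)u_c(v)+\sigma_c(w)u_c(w)\big)U_v^*\Gamma_c.
\end{equation}

Fix $c$, and let $\mathbf 1_c$ be the indicator function of $\{v:d_c(v)=\rho\}$. Let $vw$ be an edge. Then $|d_c(v)-d_c(w)|\leq 1$. We cannot have $d_c(v)=d_c(w)<\rho$, as this would give an odd closed walk, and hence an odd cycle, of length less than $2\rho$. Therefore $\sigma_c(v)+\sigma_c(w)=2(-1)^\rho\mathbf 1_c(v)\mathbf 1_c(w)$, and so
\begin{equation}\label{eq:split}
\sigma_c(v)u_c(v)+\sigma_c(w)u_c(w)=\sigma_c(v)\big(u_c(v)-u_c(w)\big)+2(-1)^\rho\mathbf 1_c(v)\mathbf 1_c(w)u_c(w).
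\end{equation}

Along an edge, each of the functions $a_{c'}$ changes by a factor of at most $e^\lambda$, and hence so does $r$. Thus Lemma~\ref{lem:lipschitz} applies to $u_c$, and the first term on the right of (\ref{eq:split}) is $(2\sinh\lambda)u_c$-small. Since $r(w)\geq a_w(w)=\omega_w$, we have $\mathbf 1_c(w)u_c(w)\leq We^{-\lambda\rho}$ for all $w$. The second term is a function of $v$ times a function of $w$, so it is $2We^{-\lambda\rho}$-small.

Finally, the kernel $(v,w)\mapsto U_v^*\Gamma_c$ is $1$-small and $\sum_cu_c(v)\leq R(v)$. The result now follows from (\ref{eq:expand}) and Lemma~\ref{lem:rules}.
\end{proof}

To keep $R(v)$ small we use heavy-tailed weights. The idea is borrowed from the random-shift graph decompositions of Miller, Peng and Xu \cite{MPX}.

\begin{lemma}\label{lem:random}
Let $q_1,\dots,q_n>0$, let $E_1,\dots,E_n$ be independent exponential random variables of mean $1$, and let $a_c=(q_c/E_c)^2$. Then $R=\sum_ca_c/\max_ca_c$ satisfies $\E\, e^{R/2}\leq 5$.
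\end{lemma}

\begin{proof}
By scaling, assume that $\sum_cq_c=1$. The variable $\tau_c=E_c/q_c$ is exponential with rate $q_c$, so $\tau=\min_c\tau_c$ is exponential with rate $1$. Condition on $\tau$ and on the index $c_0$ attaining the minimum. We have $R=1+\sum_{c\neq c_0}(\tau/\tau_c)^2$. By memorylessness, the variables $\tau_c-\tau$ for $c\neq c_0$ are independent and exponential with rates $q_c$. In particular,
$$\E\big[(\tau/\tau_c)^2\mid\tau,c_0\big]\leq\int_0^\infty\frac{q_c\tau^2}{(\tau+x)^2}\,dx=q_c\tau.$$
Let $s=\sqrt e-1$. By convexity, $e^{x/2}\leq 1+sx$ for $0\leq x\leq 1$, so
$$\E\big[e^{R/2}\mid\tau,c_0\big]\leq\sqrt e\prod_{c\neq c_0}(1+sq_c\tau)\leq\sqrt e\,e^{s\tau}.$$
Averaging over $\tau$ gives $\E\, e^{R/2}\leq\sqrt e/(1-s)<5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $L(1)=3$, we may assume that $k\geq 2$. Let $n=2^k+1$, $\rho=1200k^2$ and $\lambda=1/(100k)$. Note that $5\leq n\leq e^k$ and $k\leq n/2$. Suppose that $G_1,\dots,G_k$ are the colour classes of a colouring of $K_n$ with no monochromatic odd cycle of length at most $2\rho$. Lemma~\ref{lem:theta} with $g=2\rho-1\geq k+1$ gives $\vartheta(\overline{G_i})\leq 5/2$ for all $i$.

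Take independent exponential random variables $E_{i,c}$ of mean $1$, for $i\in[k]$ and $c\in[n]$. Apply Lemma~\ref{lem:unitary} to $G_i$ with weights $\omega_c=E_{i,c}^{-2}$, and denote the resulting quantities by $W_i$, $R_i$ and $\eta_i$. For fixed $v$, the variables $R_1(v),\dots,R_k(v)$ are independent, and Lemma~\ref{lem:random} applies to each of them with $q_c=e^{-\lambda d_c(v)/2}$. By Markov's inequality and a union bound, the probability that $\sum_iR_i(v)>8k$ for some $v$ is at most
$$n\cdot 5^ke^{-4k}\leq(5e^{-3})^k<1/2.$$
The probability that some $E_{i,c}$ lies outside $[n^{-3},n]$ is at most $kn(n^{-3}+e^{-n})<1/2$. We can therefore fix the weights so that $\sum_iR_i(v)\leq 8k$ for all $v$ and $W_i\leq n^8$ for all $i$.

As $e^{-\lambda\rho}=e^{-12k}\leq n^{-12}$, every vertex $v$ now satisfies
$$\sum_{i=1}^k\eta_i(v)\leq 16k\sinh\lambda+\frac{2k}{n^3}\leq 0.162+0.032<\frac15.$$
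Lemma~\ref{lem:rank} gives $n\leq 2^k$, a contradiction.
\end{proof}

\subsection{The lower bound}

For a positive integer $\Lambda$, let
$$\mathcal R(\Lambda)=\{(h,q)\in\mathbb Z^2:\ h\geq 1,\ -1-\Lambda(h-1)\leq q\leq 1\},$$
and write $\pm\mathcal R(\Lambda)$ for the union of this set and its negative.

\begin{df}
A \emph{system} consists of finitely many \emph{coordinates}. Coordinate $i$ has a set $X_i$ of $T_i+1\geq 2$ consecutive integers, a positive integer \emph{slope} $\Lambda_i$, a real \emph{margin} $m_i\geq 1/2$, and a \emph{position function} $p_i:X\to\mathbb R$, where $X=\prod_jX_j$. Any two values of $p_i$ must differ by an integer, and the following must hold.
\begin{enumerate}
\item[(S1)] For all distinct $x,y\in X$, there is some $i$ with $(x_i-y_i,\,p_i(x)-p_i(y))\in\pm\mathcal R(\Lambda_i)$.
\item[(S2)] For every $x\in X$, there is some $i$ such that either $p_i(x)\geq m_i$ and $x_i\neq\max X_i$, or $p_i(x)\leq-m_i$ and $x_i\neq\min X_i$.
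\end{enumerate}
The \emph{cost} of the system is $\sum_iT_i\Lambda_i$.
\end{df}

We first show that a system yields a colouring, in which coordinate $i$ is represented by $T_i\Lambda_i$ colours.

\begin{lemma}\label{lem:realise}
Let $M\geq 1/2$, and suppose that there is a system of cost at most $k$ in which all margins are at least $M$. Then $K_{2^k+1}$ has a $k$-edge-colouring and a vertex $o$ such that every monochromatic odd cycle contains $o$ and has length at least $2M+2$.
\end{lemma}

\begin{proof}
Adding a coordinate with $X_i=\{0,1\}$, $\Lambda_i=1$, $m_i=M$ and $p_i=0$ preserves (S1) and (S2), so we may assume that the cost is exactly $k$. The colours are the pairs $(i,j)$ with $1\leq j\leq T_i\Lambda_i$. The vertices are $o$ and the $2^k$ binary vectors $b=(b_{ij})$ indexed by the colours. For such a vector, define $x(b)\in X$ and real numbers $f_{ij}(b)$ by
$$x(b)_i=\min X_i+\Big\lfloor\frac1{\Lambda_i}\sum_jb_{ij}\Big\rfloor,\qquad f_{ij}(b)=p_i(x(b))+2\sum_{l<j}b_{il}.$$
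We claim the following.
\begin{enumerate}
\item[(a)] For all $b\neq b'$, there is a colour $(i,j)$ with $b_{ij}\neq b'_{ij}$ and $|f_{ij}(b)-f_{ij}(b')|\leq 1$.
\item[(b)] For every $b$, there is a colour $(i,j)$ such that either $b_{ij}=0$ and $f_{ij}(b)\geq M$, or $b_{ij}=1$ and $f_{ij}(b)\leq-M$.
\end{enumerate}

To prove (a), suppose first that $x(b)=x(b')$. Choose $i$ such that $b_{ij}\neq b'_{ij}$ for some $j$, and take the least such $j$. Then $f_{ij}(b)=f_{ij}(b')$.

Otherwise, after possibly exchanging $b$ and $b'$, (S1) gives a coordinate $i$ for which $h=x(b)_i-x(b')_i$ and $q=p_i(x(b))-p_i(x(b'))$ satisfy $(h,q)\in\mathcal R(\Lambda_i)$. Let $s=\lfloor|q|/2\rfloor$. Then $|q+2s|\leq 1$ and $0\leq s\leq\Lambda_i(h-1)$. The partial sums $\sum_{l<j}(b_{il}-b'_{il})$, for $1\leq j\leq T_i\Lambda_i+1$, start at $0$, change by at most $1$ at each step, and end at a value of at least $\Lambda_i(h-1)+1$. So at some index $j$ they step from $s$ to $s+1$. For this $j$ we have $b_{ij}\neq b'_{ij}$ and $f_{ij}(b)-f_{ij}(b')=q+2s$, as required.

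To prove (b), apply (S2) to $x=x(b)$. If $p_i(x)\geq m_i$ and $x_i\neq\max X_i$, then $b_{ij}=0$ for some $j$, and $f_{ij}(b)\geq p_i(x)\geq M$. If $p_i(x)\leq-m_i$ and $x_i\neq\min X_i$, then $b_{ij}=1$ for some $j$, and the least such $j$ has $f_{ij}(b)=p_i(x)\leq-M$.

Give each edge $bb'$ a colour as in (a), and each edge $ob$ a colour as in (b). Consider an odd cycle of colour $(i,j)$. The bit $b_{ij}$ changes along each edge not containing $o$, so the cycle contains $o$. Deleting $o$ leaves a path of odd length, whose ends therefore have different values of this bit. By (b), $f_{ij}$ is at least $M$ at one end and at most $-M$ at the other. By (a), the path has at least $2M$ edges.
\end{proof}

Let $\mu=5^\beta$ and $\nu=(5/2)^\beta$, so that $\mu+2\nu=5$ and $1<\nu<\mu<3$. The next lemma splits one coordinate into two, both with larger margins.

\begin{lemma}\label{lem:splitting}
Consider a system, and a coordinate with parameters $(T_i,\Lambda_i,m_i)=(T,\Lambda,m)$. Then there is a system in which this coordinate is replaced by two coordinates with parameters
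$$(T,\,5\Lambda,\,\mu m)\qquad\text{and}\qquad(2\lceil m\rceil,\,5,\,\nu m),$$
while the parameters of all other coordinates are unchanged.
\end{lemma}

\begin{proof}
Let $t=\lceil m\rceil$. Add a coordinate $*$ with $X_*=\{-t,\dots,t\}$, and for $(x,z)\in X\times X_*$ define
$$p'_i(x,z)=p_i(x)+2z,\qquad p'_*(x,z)=2p_i(x)-z,$$
and $p'_j(x,z)=p_j(x)$ for all other $j$. Any two values of one of these functions differ by an integer.

We first check (S2) at a point $(x,z)$. There is nothing to prove if $x$ satisfied (S2) through a coordinate other than $i$. So suppose that $p_i(x)\geq m$ and $x_i\neq\max X_i$; the remaining case is symmetric. If $z=t$, then $p'_i(x,z)\geq 3m\geq\mu m$. Otherwise $z\neq\max X_*$, and
$$p'_i(x,z)+2p'_*(x,z)=5p_i(x)\geq\mu m+2\nu m,$$
so $p'_i(x,z)\geq\mu m$ or $p'_*(x,z)\geq\nu m$. In each case (S2) holds.

Next we check (S1) for distinct points $(x,z)$ and $(y,z')$. Write $d=z-z'$. If $x=y$, then $d\neq 0$, and coordinate $*$ gives the pair $(d,-d)\in\pm\mathcal R(5)$. If $x$ and $y$ satisfied (S1) through a coordinate other than $i$, then that coordinate still works. So, after possibly exchanging the two points, we may assume that
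$$(h,q)=(x_i-y_i,\,p_i(x)-p_i(y))\in\mathcal R(\Lambda).$$
It suffices to show that $(h,q+2d)\in\mathcal R(5\Lambda)$ or $(d,2q-d)\in\pm\mathcal R(5)$.

Suppose that $d\geq 0$. If $q+2d\leq 1$, then $(h,q+2d)\in\mathcal R(\Lambda)\subseteq\mathcal R(5\Lambda)$. Otherwise $d\geq 1$ and $2-2d\leq q\leq 1$. This gives $-1-5(d-1)\leq 2q-d\leq 1$, so $(d,2q-d)\in\mathcal R(5)$.

Now suppose that $d=-f$ with $f\geq 1$. Note that $q-2f\leq 1$. There are three cases.
\begin{itemize}
\item If $f\leq-2q-2$, then $q-2f\geq 5q+4\geq-1-5\Lambda(h-1)$, so $(h,q-2f)\in\mathcal R(5\Lambda)$.
\item If $f=q=1$, then $(h,q-2f)=(h,-1)\in\mathcal R(5\Lambda)$.
\item Otherwise $f\geq-2q-1$ and $q\leq 2f-2$. These inequalities say that
$$-1-5(f-1)\leq-2q-f\leq 1,$$
so $-(d,2q-d)=(f,-2q-f)\in\mathcal R(5)$.
\end{itemize}
This proves (S1).
\end{proof}

It remains to iterate this step and to bound the cost.

\begin{lemma}\label{lem:cost}
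For every $M\geq 2$, there is a system of cost $O(M^{1/\beta}\log M)$ in which all margins are at least $M$.
\end{lemma}

\begin{proof}
Start with a single coordinate with $X_1=\{0,1\}$, $\Lambda_1=1$, $m_1=1/2$ and $p_1(x)=1/2-x_1$. This is a system. We proceed in rounds. In each round, we apply Lemma~\ref{lem:splitting} once to each coordinate whose margin is less than $M$ at the start of the round. After $\lceil\log_\nu(2M)\rceil$ rounds, all margins lie in $[M,\mu M)$.

Let $\gamma=1/\beta$, so that $\mu^\gamma=5$ and $\nu^\gamma=5/2$, and consider
$$\Phi=\sum_im_i^{1-\gamma}\qquad\text{and}\qquad\Psi=\sum_iT_i\Lambda_im_i^{-\gamma}.$$
Since $\mu^{1-\gamma}+\nu^{1-\gamma}=(\mu+2\nu)/5=1$, splitting does not change $\Phi$. So $\Phi=2^{\gamma-1}$ throughout. When a coordinate of margin $m$ is split, its own term in $\Psi$ is unchanged, because $5\Lambda(\mu m)^{-\gamma}=\Lambda m^{-\gamma}$. As $\lceil m\rceil\leq 2m$, the added coordinate contributes
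$$10\lceil m\rceil(\nu m)^{-\gamma}\leq 8m^{1-\gamma}.$$
Hence each round increases $\Psi$ by at most $8\Phi$, and at the end $\Psi=O(\log M)$. The final cost is at most $(\mu M)^\gamma\Psi=O(M^\gamma\log M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k$ be large and let $M=c(k/\log k)^\beta$, where $c>0$ is a sufficiently small constant. The system given by Lemma~\ref{lem:cost} has cost at most $k$, so $L(k)\geq 2M+2$ by Lemma~\ref{lem:realise}.
\end{proof}

\subsection{Complements of odd cycles}

Identify the vertex set of $C_g$ with $\mathbb Z_g$. A subset of $\mathbb Z_g^k$ is independent in the $k$th strong power of $\overline{C_g}$ exactly when any two of its elements differ by $\pm1$ in some coordinate. So there is such a set of size $n$ if and only if $K_n$ is a union of $k$ graphs, each with a homomorphism to $C_g$.

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
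For the upper bound, apply Lemmas~\ref{lem:cost} and~\ref{lem:realise} with $M=g$, and let $G$ be a colour class of the resulting colouring. We need a homomorphism from $G$ to $C_g$. Let $V_0,V_1$ be the parts of a bipartition of $G-o$. Replace $o$ by two vertices $o_0\in V_0$ and $o_1\in V_1$, each joined to the neighbours of $o$ in the opposite part. A path from $o_0$ to $o_1$ gives an odd cycle in $G$, so $\dist(o_0,o_1)\geq g$. Map $v\in V_0$ to $\min\{\dist(o_0,v),g-1\}$ and $v\in V_1$ to $\min\{\dist(o_0,v),g\}$. Adjacent vertices receive consecutive integers, while $o_0$ and $o_1$ receive $0$ and $g$. Reducing modulo $g$ gives the homomorphism.

For the lower bound, let $g\geq 20k$, and suppose that $K_n$ is the union of graphs $G_1,\dots,G_k$ with homomorphisms $\phi_i:G_i\to C_g$. Then $\vartheta(\overline{G_i})\leq\chi(G_i)\leq 3$. Let $\theta=\pi/g$ and $\zeta=-e^{\mathrm i\theta}$, so that $\zeta^g=1$, and put $U_{i,v}=\zeta^{\phi_i(v)}$. Let $a$ be the integer with $|a-g/4|=1/4$, so that $\sin(2a\theta)=\cos(\theta/2)$. On an edge $vw$ of $G_i$ we have $\phi_i(w)-\phi_i(v)=\pm1$, and hence
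$$1+U_{i,v}^*U_{i,w}=1-\cos\theta-\mathrm i\,\frac{\sin\theta}{\cos(\theta/2)}\,\sin\big(2a\theta(\phi_i(w)-\phi_i(v))\big).$$
The last sine is a $1$-small kernel, as in the proof of Lemma~\ref{lem:lipschitz}. So the left-hand side is $\eta$-small on $G_i$ with
$$\eta=1-\cos\theta+2\sin(\theta/2)\leq\theta+\theta^2/2\leq\frac1{5k}.$$
Lemma~\ref{lem:rank} gives $n\leq 2^k$. Thus $\kappa(g)>g/20$.
\end{proof}

\section{Concluding remarks}

We have not determined the exponent of $L(k)$. Our results show that every limit point of $\log L(k)/\log k$ lies between $\beta$ and $2$. In Theorem~\ref{thm:upper}, one factor of $k$ comes from adding the errors of the $k$ colours, and the other is the factor $\log n$ lost in combining the bipartitions of different balls. The proof of Theorem~\ref{thm:cycles} avoids the second loss for a special class of colourings. It shows that if one vertex meets all monochromatic odd cycles in a $k$-edge-colouring of $K_{2^k+1}$, then one of these cycles has length less than $20k$. Both our construction and that of Day and Johnson have such a vertex, so a superlinear lower bound would require colourings of a different kind.

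Janzer and Yip \cite{JY} explained why their bound cannot be substantially improved by replacing the theta function with a smaller submultiplicative graph parameter. Lemma~\ref{lem:rank} escapes this obstacle because it is not a multiplicative estimate. It gives the exact bound $2^k$ while the total error is small, and gives nothing afterwards. For the same reason, it does not improve the upper bound on the Shannon capacity of $\overline{C_g}$.

Finally, answering a question of Alon, Luo and Xu \cite{LX} showed that $k$-edge-colourings of $K_{r^k+1}$ always have a monochromatic subgraph of diameter $O(k^{3/2}r^{k/2}\log r)$ that is not $r$-colourable. It would be interesting to know whether a bound polynomial in $k$ holds for each fixed $r\geq 3$. Lemma~\ref{lem:unitary} relies on all local $2$-colourings changing sign together along an edge, and we do not know a substitute for this when $r\geq 3$.

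\end{document}
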